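\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Reductions of Mordell--Weil Groups]{Lower Bounds for the Reductions of a Mordell--Weil Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
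\subjclass[2020]{11G10, 11G50, 11J95, 11N36}

\begin{abstract}
Let $\Gamma$ be a group of rank $r\ge1$ of rational points on a geometrically simple abelian variety of dimension $g$ over a number field. We show that the number of primes modulo which $\Gamma$ has at most $y$ elements is $O(y^{1/g+2/r})$. The classical exponent is $1+2/r$, and the term $1/g$ cannot be lowered. On any abelian variety, a point with Zariski dense multiples has order at least $\Nm\fp^{g/(2g+1)-\epsilon}$ modulo almost all primes $\fp$, where the classical exponent is $1/3$. We deduce a power saving on average for Silverman's greatest common divisors, and a geometric sieve on $\Gamma$ under an explicit condition on the rank. For finite subschemes and $g\ge4$, rank three suffices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$, and let $\Gamma\subseteq A(K)$ be a free abelian group of rank $r\ge1$. For a prime $\fp$ of good reduction we write $\Gamma_\fp$ for the image of $\Gamma$ modulo $\fp$. As in Artin's problem on primitive roots, one expects $\Gamma_\fp$ to be large for most $\fp$. The basic unconditional estimate is
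\begin{equation}\label{eq:classical}
\sum_{\#\Gamma_\fp\le y}\log\Nm\fp\ \ll\ y^{1+2/r}.
\end{equation}
It goes back to Matthews \cite{Matthews}. For elliptic curves see also Gupta--Murty \cite{GM} and Akbary--Ghioca--Murty \cite{AGM}. If $\#\Gamma_\fp\le y$, then by the box principle one of $O(y)$ non-zero points of height $O(y^{2/r})$ vanishes modulo $\fp$. Adding up their heights gives \eqref{eq:classical}.

This argument does not see the dimension of $A$. The reduction of $A$ has about $\Nm\fp^{g}$ rational points, but the lower bound that \eqref{eq:classical} gives for $\#\Gamma_\fp$ stays below $\Nm\fp$ however large the rank is. For a single point it is about $\Nm\fp^{1/3}$.

A related problem concerns the ideal $\fd(\gamma)$ modulo which a non-zero point $\gamma$ meets the zero section. Silverman \cite{Silverman} interpreted it as a greatest common divisor. For $g\ge2$ and a point $P$ with Zariski dense multiples he deduced $\log\Nm\fd(nP)=o(n^2)$ from Vojta's Conjecture, in analogy with a theorem of Bugeaud, Corvaja, and Zannier \cite{BCZ}. Following Ailon and Rudnick \cite{AR}, he also proposed the next conjecture over $\QQ$.

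\begin{conjecture}\label{conj:silverman}
If $g\ge2$ and the multiples of $P\in A(K)$ are Zariski dense in $A$, then $\fd(nP)=\fd(P)$ for infinitely many $n$.
\end{conjecture}

This predicts many integral points on $A\setminus\{0\}$. Hassett and Tschinkel \cite{HT} had asked about integral points on complements of subsets of codimension at least two, and Kresch and Tschinkel \cite{KT} studied punctured abelian surfaces numerically. To produce such points by a sieve one wants $\sum_\fp1/\#\Gamma_\fp$ to converge. The exponent in \eqref{eq:classical} is too large for this in every rank.

Our main result replaces the term $1$ in that exponent by $1/g$. Suppose from now on that $\Gamma$ is Zariski dense in $A$. We set
\[
\rho=g\cdot\min_B\frac{\rk\,\Gamma/(\Gamma\cap B)}{g-\dim B}
\qquad\text{and}\qquad
\kappa=\frac1g+\frac2\rho,
\]
where $B$ runs over the abelian subvarieties of $A_{\overline K}$ other than $A_{\overline K}$ itself. Then $1\le\rho\le r$. We have $\rho=r$ if $A$ is geometrically simple, and also if $r=1$.

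Fix a projectively normal embedding $A\subseteq\PP^n_K$ by a symmetric line bundle. Fix also a finite set $S$ of primes such that the ring $\cO_S$ of $S$-integers is principal and the closure $\cA$ of $A$ in $\PP^n_{\cO_S}$ is an abelian scheme. The letter $\fp$ always denotes a prime outside $S$.

\begin{theorem}\label{thm:main}
For all $y\ge1$ we have
\[
\sum_{\#\Gamma_\fp\le y}\log\Nm\fp\ \ll\ y^{1/g+2/\rho}.
\]
\end{theorem}

Since $\#\Gamma_\fp\le(1+\sqrt{\Nm\fp})^{2g}$, the left-hand side is $\gg y^{1/g}$ for large $y$. So the exponent tends to the optimal one as $\rho$ grows.

\begin{corollary}\label{cor:order}
Let $\epsilon(x)>0$ tend to $0$ as $x\to\infty$. For all primes outside a set of natural density zero we have
\[
\#\Gamma_\fp\ \ge\ \epsilon(\Nm\fp)\,\Nm\fp^{\,g\rho/(2g+\rho)}.
\]
In particular, a point with Zariski dense multiples has order at least $\epsilon(\Nm\fp)\,\Nm\fp^{\,g/(2g+1)}$ modulo almost all $\fp$.
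\end{corollary}

For a single point the exponent is $2/5$ on a surface, and it tends to $1/2$ as $g$ grows.

Fix a basis of $\Gamma$ and let $|\gamma|$ be the largest absolute value of a coordinate of $\gamma\in\Gamma$. Put $\Gamma(R)=\{\gamma:|\gamma|\le R\}$. For $\gamma\ne0$ we define $\fd(\gamma)$ as the ideal of $\cO_S$ that is divisible by $\fp^e$ exactly when $\gamma\equiv0$ modulo $\fp^e$. The bound that comes from the height is $\log\Nm\fd(\gamma)\ll|\gamma|^2$.

\begin{theorem}\label{thm:gcd}
Suppose $\rho=r$. For $R\ge2$ we have
\[
\log\Nm\lcm\{\fd(\gamma):0\ne\gamma\in\Gamma(R)\}\ \ll\ R^{2+r/g}
\]
and
\[
\sum_{0\ne\gamma\in\Gamma(R)}\log\Nm\fd(\gamma)\ \ll\
\begin{cases}
R^{2+r/g}&\text{if }r<2+r/g,\\
R^r\log R&\text{if }r=2+r/g,\\
R^r&\text{if }r>2+r/g.
\end{cases}
\]
\end{theorem}

For a point $P$ as in Conjecture~\ref{conj:silverman}, the average of $\log\Nm\fd(nP)$ over $n\le R$ is therefore $O(R^{1+1/g})$.

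The geometric sieve of Ekedahl \cite{Ekedahl}, see also Poonen \cite{Poonen}, says that few lattice points in affine space meet a subscheme of codimension two modulo a large prime. Our estimates lead to a version on $\Gamma$. By a \emph{coset} we mean a translate of an abelian subvariety of positive dimension. Densities in $\Gamma$ are taken along the sets $\Gamma(R)$.

\begin{theorem}\label{thm:sieve}
Let $Z\subseteq A$ be a closed subset of dimension $z\ge0$ such that $Z_{\overline K}$ contains no coset, and let $\cZ$ be its closure in $\cA$. Let $E_\fp$ be the set of $\gamma\in\Gamma$ whose reduction modulo $\fp$ lies in $\cZ$. Suppose that
\begin{equation}\label{eq:threshold}
\frac1g+\frac2\rho<\frac1{z+1}.
\end{equation}
Then for $M\ge2$ the upper density of $\bigcup_{\Nm\fp>M}E_\fp$ is $O(1/\log M)$. Consequently, for each finite $S'\supseteq S$, the points of $\Gamma$ that are $S'$-integral on $\cA\setminus\cZ$ have a density, and this density tends to $1$ as $S'$ exhausts the primes.
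\end{theorem}

No extension of $K$ is made here. If $A$ is geometrically simple and $Z$ is finite, then \eqref{eq:threshold} holds for $r\ge5$ when $g=2$, for $r\ge4$ when $g=3$, and for $r\ge3$ when $g\ge4$. It never holds for $r\le2$. In particular, we do not prove Conjecture~\ref{conj:silverman}. In rank one we obtain only Theorems~\ref{thm:main} and~\ref{thm:gcd} and Corollary~\ref{cor:order}.

The proof of Theorem~\ref{thm:main} collects all primes in a single determinant. Using congruences at many primes in this way is the principle of Gallagher's larger sieve \cite{Gallagher} and of Salberger's global form \cite{Salberger} of the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. Walsh \cite{Walsh} used a related argument to show that sets occupying few residue classes lie largely on hypersurfaces of small degree. In our situation such hypersurfaces are excluded by the zero estimates of Masser--W\"ustholz \cite{MW} and Philippon \cite{Philippon}, which we recall in \S\ref{sec:zero}. Theorem~\ref{thm:sieve} needs in addition an auxiliary form that vanishes on many translates of $Z$, and a count in the style of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST}.

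\section{A review of zero estimates}\label{sec:zero}

The material in this section is standard. Implied constants, and the constants $c_0,c_1,c_2$, may depend on $K$, on $S$, on the embedding of $A$, on the basis of $\Gamma$, and later on $Z$.

Let $h$ be the absolute logarithmic Weil height on $\PP^n(\overline K)$. On $A(\overline K)$ it differs from the N\'eron--Tate height by a bounded function. Hence
\begin{equation}\label{eq:height}
h(Q+\gamma)\ll h(Q)+R^2\qquad\text{for }Q\in A(\overline K),\ \gamma\in\Gamma(R),\ R\ge1.
\end{equation}
As $\cO_S$ is principal, each $\gamma\in\Gamma$ has a vector of projective coordinates $x(\gamma)\in\cO_S^{n+1}$ whose entries generate the unit ideal. Let $S_\infty$ be the union of $S$ and the archimedean places. With the absolute values $\|\cdot\|_v$ normalized for the product formula, we have
\begin{equation}\label{eq:product}
\sum_{v\in S_\infty}\log\max_i\|x_i(\gamma)\|_v=[K:\QQ]h(\gamma),
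\qquad
\sum_{\fp}\ord_\fp(a)\log\Nm\fp=\sum_{v\in S_\infty}\log\|a\|_v
\end{equation}
for all $\gamma\in\Gamma$ and $a\in K^\times$.

By projective normality and Riemann--Roch, the part of degree $k\ge1$ of the homogeneous coordinate ring of $A$ has dimension $h^0(A,\cO(1))k^g$. It has a basis consisting of monomials.

The following is the case without multiplicities of \cite[Th\'eor\`eme~2.1]{Philippon}.

\begin{theorem}\label{thm:philippon}
There is a constant $c_0\ge1$ with the following property. Let $\Sigma\subseteq A(\overline K)$ be a finite set containing $0$. Suppose that a form of degree $k\ge1$ vanishes at all sums of $g$ elements of $\Sigma$, but not on all of $A$. Then there is an abelian subvariety $B\ne A_{\overline K}$ such that
\[
\#\bigl((\Sigma+B)/B\bigr)\le c_0k^{g-\dim B}.
\]
\end{theorem}

\begin{corollary}\label{cor:zero}
There is a constant $c_1\ge1$ such that for $k\ge1$ and $R\ge c_1k^{g/\rho}$, every form of degree $k$ that vanishes on $\Gamma(R)$ vanishes on $A$.
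\end{corollary}

\begin{proof}
Choose $c_1$ with $(c_1/g)^{\rho/g}>c_0$ and put $\Sigma=\Gamma(R/g)$. Sums of $g$ elements of $\Sigma$ lie in $\Gamma(R)$. Let $B$ be an abelian subvariety of codimension $b\ge1$. At least $\rho b/g$ members of the basis of $\Gamma$ are independent modulo $B$. Therefore
\[
\#\bigl((\Sigma+B)/B\bigr)\ge(R/g)^{\rho b/g}\ge(c_1/g)^{\rho b/g}k^b>c_0k^b.
\]
So no $B$ satisfies the conclusion of Theorem~\ref{thm:philippon}.
\end{proof}

\section{A counting lemma}\label{sec:count}

This section is used only for Theorem~\ref{thm:sieve}. Let $G$ be an abelian variety in a projective space over an algebraically closed field of any characteristic. The degree of a closed subset of $G$ is the sum of the degrees of its irreducible components. It is invariant under translation, and $\deg(V\cap V')\le\deg V\cdot\deg V'$ by B\'ezout's inequality.

\begin{lemma}\label{lem:count}
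Let $V\subseteq G$ be a closed subset of dimension at most $z$ and degree at most $d$. Suppose that every irreducible closed subvariety of $V$ of degree at most $d^{2^z}$ has finite stabilizer. Then every non-empty finite set $T\subseteq G$ satisfies
\[
\#(V\cap T)\le c(z,d)\,\#(T-T)^{z/(z+1)},
\]
where $c(z,d)$ depends only on $z$ and $d$.
\end{lemma}

\begin{proof}
We use induction on $z$, the case $z=0$ being clear. By treating the components separately we may assume that $V$ is irreducible of dimension $z\ge1$. Put $m=\#(V\cap T)$ and $D=\#(T-T)$.

For an irreducible closed $W\subseteq G$ of positive dimension, let
\[
V_W=\{x\in V:x+W\subseteq V\}.
\]
The stabilizer of $V$ is finite, so $V-w\ne V$ for some $w\in W$. The set $V\cap(V-w)$ contains $V_W$, and it has dimension at most $z-1$ and degree at most $d^2$. By induction,
\[
\#(V_W\cap T)\le c(z-1,d^2)D^{(z-1)/z}.
\]
Let $m_0$ be $d^z$ times the right-hand side. If $m\le2m_0$ we are done, so assume $m>2m_0$.

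We choose $x_0,\dots,x_z\in V\cap T$ successively, in such a way that every component through $0$ of
\[
V_i=(V-x_0)\cap\dots\cap(V-x_i)
\]
has dimension at most $z-i$. The point $x_0$ is arbitrary. For $1\le i\le z$ the set $V_{i-1}$ has at most $d^z$ components. It suffices to take $x_i$ outside $V_W$ for each component $W$ of $V_{i-1}$ of positive dimension, since then $W\not\subseteq V-x_i$. This excludes at most $m_0$ points. So there are at least $(m/2)^{z+1}$ such tuples.

For such a tuple put $b_i=x_i-x_0\in T-T$. Then $x_0$ is an isolated point of $V\cap(V-b_1)\cap\dots\cap(V-b_z)$. Hence each value of $(b_1,\dots,b_z)$ comes from at most $d^{z+1}$ tuples. We obtain $(m/2)^{z+1}\le d^{z+1}D^z$, as required.
\end{proof}

For a prime power $\fq=\fp^e$ with $e\ge1$, let $\nu(\fq,R)$ be the cardinality of the image of $\Gamma(R)$ in $\cA(\cO_S/\fq)$.

\begin{corollary}\label{cor:count}
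Let $Z\subseteq A$ be closed of dimension $z$, suppose that $Z_{\overline K}$ contains no coset, and define $E_\fp$ as in Theorem~\ref{thm:sieve}. For all but finitely many $\fp$, and all $R\ge1$, we have
\[
\#\bigl(E_\fp\cap\Gamma(R)\bigr)\ll R^r\,\nu(\fp,R)^{-1/(z+1)}.
\]
\end{corollary}

\begin{proof}
The geometric fibers of $\cZ$ have dimension at most $z$ and degree at most $d=\deg Z$. We claim that all but finitely many of them satisfy the hypothesis of Lemma~\ref{lem:count}.

Suppose that for infinitely many $\fp$ the fiber contains a subvariety $V_\fp$ of degree at most $d^{2^z}$ with infinite stabilizer. Each $V_\fp$ is the zero set of boundedly many forms of bounded degree. Let $\Omega$ be a non-principal ultraproduct of the algebraic closures of these residue fields. It is an algebraically closed extension of $K$. The ultraproducts of the forms define a non-empty closed subset of $Z_\Omega$ with infinite stabilizer. So $Z_\Omega$ contains a translate of an abelian subvariety $B\ne0$. Now $B$ is defined over $\overline K$, and so is the non-empty closed set $\{x:x+B\subseteq Z_\Omega\}$. Thus $Z_{\overline K}$ contains a coset. This contradiction proves the claim.

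Let $T$ be the image of $\Gamma(R)$ modulo $\fp$, and put $\nu=\#T$. As $\Gamma(2R)$ is covered by $O(1)$ translates of $\Gamma(R)$, we have $\#(T-T)\ll\nu$. By Lemma~\ref{lem:count}, only $O(\nu^{z/(z+1)})$ points of $T$ lie on $\cZ$.

Let $f$ be the number of elements of $\Gamma(2R)$ that vanish modulo $\fp$. Each fiber of $\Gamma(R)\to T$ has at most $f$ elements. Each point of $T$ has at least $f$ preimages in $\Gamma(3R)$, so $f\ll R^r/\nu$. The corollary follows.
\end{proof}

\section{A group of rational points: primes with few residue classes}\label{sec:primes}

For a prime power $\fq=\fp^e$ we write $\Lambda(\fq)=\log\Nm\fp$. The aim of this section is the following proposition, from which we then deduce Theorems~\ref{thm:main} and~\ref{thm:gcd}.

\begin{proposition}\label{prop:key}
There is a constant $c_2\ge1$ such that for all $y\ge1$ and $R\ge c_2y^{1/\rho}$ we have
\[
\sum_{\nu(\fq,R)\le y}\Lambda(\fq)\ll y^\kappa,
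\]
where $\fq$ runs over prime powers. The implied constant is independent of $R$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:key}}
Put $k=\lceil(2y)^{1/g}\rceil$ and $R_0=c_1k^{g/\rho}$. We fix $c_2$ so that $R_0\le c_2y^{1/\rho}$ for all $y\ge1$. Thus $R_0\le R$.

Let $M_1,\dots,M_m$ be monomials that form a basis in degree $k$ of the coordinate ring of $A$. Then $2y\le m\ll y$. By Corollary~\ref{cor:zero}, no non-trivial linear combination of them vanishes on $\Gamma(R_0)$. So there are $\gamma_1,\dots,\gamma_m\in\Gamma(R_0)$ such that
\[
\Delta=\det\bigl(M_i(x(\gamma_j))\bigr)_{1\le i,j\le m}\in\cO_S
\]
is non-zero.

Suppose $\nu(\fp^e,R)\le y$. Then the $\gamma_j$ fall into at most $y$ classes modulo $\fp^e$. Choose one representative in each class. If $\gamma_j$ is congruent to the representative $\gamma_l$, then $x(\gamma_j)\equiv u\,x(\gamma_l)$ modulo $\fp^e$ for some $u\in\cO_S$. For $j\ne l$ we subtract $u^k$ times column $l$ from column $j$. These operations do not change $\Delta$, and they make at least $m-y\ge m/2$ columns divisible by $\fp^e$. Hence
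\[
\ord_\fp(\Delta)\ge em/2.
\]
In particular, for each $\fp$ there are at most $2\ord_\fp(\Delta)/m$ exponents $e\ge1$ with $\nu(\fp^e,R)\le y$. Therefore
\begin{equation}\label{eq:lower}
\sum_{\nu(\fq,R)\le y}\Lambda(\fq)\le\frac2m\sum_\fp\ord_\fp(\Delta)\log\Nm\fp.
\end{equation}

On the other hand, we expand the determinant at each place in $S_\infty$. By \eqref{eq:product} and \eqref{eq:height},
\[
\sum_\fp\ord_\fp(\Delta)\log\Nm\fp\le[K:\QQ]\Bigl(\log m!+k\sum_{j=1}^mh(\gamma_j)\Bigr)\ll m\,(\log m+kR_0^2).
\]
So the right-hand side of \eqref{eq:lower} is $O(\log m+kR_0^2)=O(y^{1/g+2/\rho})$. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:order}}
We have $\nu(\fp,R)\le\#\Gamma_\fp$ for every $R$. So the theorem follows from Proposition~\ref{prop:key}.

For the corollary note that $1/\kappa=g\rho/(2g+\rho)$. Fix $\delta>0$. If $x$ is large, an exceptional prime with $\sqrt x<\Nm\fp\le x$ satisfies $\#\Gamma_\fp\le\delta x^{1/\kappa}$. By the theorem there are $O(\delta^\kappa x/\log x)$ such primes. There are $O(\sqrt x)$ primes of smaller norm. As $\delta$ is arbitrary, the Prime Ideal Theorem shows that the exceptional primes have density zero. For the last assertion take $\Gamma$ cyclic, so that $\rho=1$. \qed

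\subsection{Proof of Theorem~\ref{thm:gcd}}
Let $\lambda(\fq)$ be the least value of $|\gamma|$ for a non-zero $\gamma\in\Gamma$ that vanishes modulo $\fq$. The first assertion says that
\begin{equation}\label{eq:lcm}
\sum_{\lambda(\fq)\le R}\Lambda(\fq)\ll R^{2+r/g}.
\end{equation}
We prove this for all $R\ge1$.

Fix an integer $a\ge(5c_2)^r$. Suppose that $\gamma_0\in\Gamma(R)$ is non-zero and vanishes modulo $\fq$. Each $\gamma\in\Gamma(aR)$ is congruent to the $a$ distinct points $\gamma+j\gamma_0$ with $0\le j<a$, and these lie in $\Gamma(2aR)$. Hence
\[
\nu(\fq,aR)\le\frac{\#\Gamma(2aR)}a\le y,\qquad\text{where }y=\frac{(5aR)^r}a.
\]
We have $y\ge1$ and, as $\rho=r$, also $aR\ge c_2y^{1/\rho}$. Proposition~\ref{prop:key} bounds the sum in \eqref{eq:lcm} by $O(y^\kappa)=O(R^{2+r/g})$, as claimed.

If $\lambda(\fq)\le R$, then at most $(3R/\lambda(\fq))^r$ elements of $\Gamma(R)$ vanish modulo $\fq$. Indeed, the open cubes of side $\lambda(\fq)$ around them are disjoint and lie in a cube of side $3R$. We group the $\fq$ according to $2^{j-1}<\lambda(\fq)\le2^j$ and use \eqref{eq:lcm}. This gives
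\[
\sum_{0\ne\gamma\in\Gamma(R)}\log\Nm\fd(\gamma)\le\sum_{\lambda(\fq)\le R}\Lambda(\fq)\Bigl(\frac{3R}{\lambda(\fq)}\Bigr)^r\ll R^r\sum_{1\le2^j\le2R}2^{j(2+r/g-r)}.
\]
Summing the geometric series yields the three cases. \qed

\section{A group of rational points: the geometric sieve}\label{sec:sieve}

Let $Z$ be as in Theorem~\ref{thm:sieve} and let $w=g-z$ be its codimension. Condition \eqref{eq:threshold} says that $w\ge2$ and
\[
\rho>\frac{2g(z+1)}{w-1}.
\]
Since $g\ge w$ and $z+1\ge1$, we can therefore fix a real number $\beta$ with
\begin{equation}\label{eq:beta}
\frac{2w}{w-1}<\beta<\min\Bigl\{\frac\rho{z+1},\frac{w\rho}g\Bigr\}.
\end{equation}
For $R\ge2$ put $t=\lfloor R^\beta\rfloor$. We call a prime $\fp$ \emph{light} if $\#(E_\fp\cap\Gamma(R))\le R^r/t$, and \emph{heavy} otherwise. These notions depend on $R$. The heavy primes will be controlled by Proposition~\ref{prop:key}. For the light primes we need an auxiliary form.

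\subsection{The auxiliary form}
Let $\|F\|$ denote the sum of the absolute values of the coefficients of a form $F$.

\begin{lemma}\label{lem:siegel}
Let $u_1,\dots,u_t\in\Gamma(2R)$. There is a form $F\in\ZZ[X_0,\dots,X_n]$ of degree $k\ll t^{1/w}$ that vanishes on each $Z-u_j$, does not vanish on $A$, and satisfies $\log\|F\|\ll kR^2$.
\end{lemma}

\begin{proof}
Let $k=\lceil Ct^{1/w}\rceil$, with a constant $C\ge1$ to be chosen. We first replace $Z$ by a finite set. Let $Y$ be an irreducible component of $Z_{\overline K}$, of dimension $e$ and degree $d$. Fix a finite surjective linear projection $\pi\colon Y\to\PP^e$. For each $a\in\{0,1,\dots,dk\}^e$ choose $Q_a\in Y$ with $\pi(Q_a)=(1:a_1:\dots:a_e)$. These points have bounded degree over $\QQ$ and height $O(\log 2k)$.

We claim that a form of degree $k$ that vanishes at all $Q_a-u_j$ vanishes on $Y-u_j$. This is clear if $e=0$. If $e\ge1$ and the claim fails, the form cuts out a divisor of degree $dk$ on $Y-u_j$. Translating by $u_j$ and applying $\pi$, we get a hypersurface in $\PP^e$ of degree at most $dk$. It contains a grid with $dk+1$ values in each coordinate, which is impossible.

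So it suffices to make $F$ vanish at $O(tk^z)$ points of bounded degree over $\QQ$. By \eqref{eq:height}, and since $\log2k\ll\log R$, each such point $Q$ has height $O(R^2)$. We normalize one coordinate of $Q$ to be $1$ and clear denominators by a rational integer. This gives a vector $x$ of algebraic integers that generate $\QQ(Q)$ and whose conjugates have absolute value at most $\exp(O(R^2))$. Let $\omega$ run through a $\QQ$-basis of $\QQ(Q)$ consisting of monomials of bounded degree in the entries of $x$. For a form $F$ with rational coefficients, $F(x)=0$ is equivalent to the equations
\[
\mathrm{Tr}_{\QQ(Q)/\QQ}\bigl(\omega F(x)\bigr)=0.
\]
They are linear in $F$, with integer coefficients of size $\exp(O(kR^2))$.

We look for $F$ among the integral combinations of a monomial basis in degree $k$ of the coordinate ring of $A$. There are at least $k^g=k^wk^z$ and at most $O(k^g)$ unknowns. There are $O(tk^z)$ equations, where the implied constant does not depend on $C$. For $C$ large there are at least twice as many unknowns as equations. Siegel's Lemma \cite[\S2.9]{BG} then gives a non-zero solution with $\log\|F\|\ll kR^2$. It does not vanish on $A$, because the monomials are linearly independent on $A$.
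\end{proof}

\subsection{The light primes}

\begin{proposition}\label{prop:light}
The set $\mathcal L$ of those $\gamma\in\Gamma(R)$ that lie in $E_\fp$ for some light prime $\fp$ has $o(R^r)$ elements as $R\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $\#\mathcal L\ge\epsilon R^r$ for a fixed $\epsilon\in(0,1)$ and for arbitrarily large $R$. For each $\gamma\in\mathcal L$ choose a light prime $\fp(\gamma)$ with $\gamma\in E_{\fp(\gamma)}$. Each prime is chosen at most $R^r/t$ times.

Draw $u_1,\dots,u_t$ independently and uniformly from $\Gamma(2R)$. For $\gamma\in\Gamma(R)$ and $0\le i\le t$ put
\[
\mathcal P_i(\gamma)=\{\fp(\gamma+u_j):1\le j\le i,\ \gamma+u_j\in\mathcal L\}.
\]
Fix $\gamma$ and condition on $u_1,\dots,u_{i-1}$. If $\#\mathcal P_{i-1}(\gamma)\le\epsilon t/2$, then at least $\epsilon R^r/2$ elements of $\mathcal L$ have their prime outside $\mathcal P_{i-1}(\gamma)$. All of them lie in $\gamma+\Gamma(2R)$, a set with at most $(5R)^r$ elements. In this case $\mathcal P_i(\gamma)\ne\mathcal P_{i-1}(\gamma)$ with probability at least $\eta=\epsilon/(2\cdot5^r)$.

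Thus $\#\mathcal P_t(\gamma)$ stochastically dominates the minimum of $\epsilon t/2$ and a binomial variable with parameters $t$ and $\eta$. By Chernoff's inequality, $\#\mathcal P_t(\gamma)<\eta t/2$ has probability at most $e^{-\eta t/8}$. There are only $O(R^r)$ points $\gamma$, while $t$ grows like a positive power of $R$. So for large $R$ we can fix $u_1,\dots,u_t$ such that
\begin{equation}\label{eq:many}
\#\mathcal P_t(\gamma)\ge\eta t/2\qquad\text{for all }\gamma\in\Gamma(R).
\end{equation}

Let $F$ and $k$ be given by Lemma~\ref{lem:siegel}. By \eqref{eq:beta} we have $k^{g/\rho}\ll R^{\beta g/(w\rho)}=o(R)$. So for large $R$, Corollary~\ref{cor:zero} provides $\gamma\in\Gamma(R)$ with $F(x(\gamma))\ne0$.

If $\fp\in\mathcal P_t(\gamma)$, then $\gamma$ reduces modulo $\fp$ into $\cZ-u_j$ for some $j$. This set is the closure of $Z-u_j$ in $\cA$, so $F$ vanishes on it. Hence $\fp$ divides $F(x(\gamma))\in\cO_S$. By \eqref{eq:many}, \eqref{eq:product}, and \eqref{eq:height},
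\[
\frac{\eta t}2\log2\le[K:\QQ]\bigl(\log\|F\|+kh(\gamma)\bigr)\ll t^{1/w}R^2.
\]
This is false for large $R$, because $\beta(1-1/w)>2$ by \eqref{eq:beta}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}}
Put $\theta=1/(z+1)$, so that $\kappa<\theta$. Densities are at most $1$, so we may assume that $M$ exceeds the norms of the primes excluded in Corollary~\ref{cor:count}.

Let $\fp$ be heavy with $\Nm\fp>M$. Corollary~\ref{cor:count} and \eqref{eq:beta} give
\[
\nu(\fp,R)\ll t^{z+1}=o(R^\rho).
\]
We group these primes according to $y/2<\nu(\fp,R)\le y$, with $y=1,2,4,\dots$. If $R$ is large, every $y$ that occurs satisfies $R\ge c_2y^{1/\rho}$. By Proposition~\ref{prop:key}, the group attached to $y$ contains $O(y^\kappa/\log M)$ primes. By Corollary~\ref{cor:count}, each of them satisfies $\#(E_\fp\cap\Gamma(R))\ll R^ry^{-\theta}$. Therefore
\[
\sum_{\substack{\fp\text{ heavy}\\ \Nm\fp>M}}\#\bigl(E_\fp\cap\Gamma(R)\bigr)\ll\frac{R^r}{\log M}\sum_{j\ge0}2^{j(\kappa-\theta)}\ll\frac{R^r}{\log M}.
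\]
The light primes account for $o(R^r)$ points by Proposition~\ref{prop:light}. This proves the first assertion.

A point of $\Gamma$ is $S'$-integral on $\cA\setminus\cZ$ if and only if it lies in no $E_\fp$ with $\fp\notin S'$. Imposing this only for $\Nm\fp\le M$ defines a union of residue classes modulo a subgroup of finite index. It has a density $\delta_M$, which is non-increasing in $M$. The lower and the upper density of the $S'$-integral points lie between $\delta_M-O(1/\log M)$ and $\delta_M$. So both are equal to $\lim_M\delta_M$. If $S'$ contains all primes of norm at most $M$, then $\delta_M=1$ and the density is $1-O(1/\log M)$. \qed

\section{Examples involving elliptic curves and Jacobians}

Let $C_1,\dots,C_g$ be elliptic curves over $\QQ$, given by integral Weierstrass equations and pairwise non-isogenous over $\overline\QQ$. Let $P_i\in C_i(\QQ)$ have infinite order. The denominator of the abscissa of $nP_i$ is the square of a positive integer $B_{i,n}$, and $(B_{i,n})_{n\ge1}$ is an elliptic divisibility sequence.

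The abelian subvarieties of $C_1\times\dots\times C_g$ are the partial products. So $P=(P_1,\dots,P_g)$ has Zariski dense multiples. For $S$ large enough, $\fd(nP)$ is generated by $\gcd(B_{1,n},\dots,B_{g,n})$. At each prime of $S$ the valuation of $B_{1,n}$ is $O(\log2n)$, as one sees in the formal group. Theorem~\ref{thm:gcd} therefore gives the following bound.

\begin{corollary}
For $N\ge2$ we have
\[
\sum_{n\le N}\log\gcd(B_{1,n},\dots,B_{g,n})\ll N^{2+1/g}.
\]
\end{corollary}

For comparison, $\sum_{n\le N}\log B_{i,n}$ has order $N^3$ for each $i$.

We turn to integral points. A subset of $\Gamma$ of positive density is Zariski dense in $A$. Indeed, by a theorem of Faltings \cite{Faltings}, a proper closed subset of $A$ meets $\Gamma$ in finitely many translates of subgroups. These subgroups have infinite index because $\Gamma$ is Zariski dense.

For abelian varieties with enough endomorphisms the condition on the rank is automatic.

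\begin{corollary}
Suppose that $A$ is geometrically simple of dimension $g\ge4$ and that $\End_K(A)$ has rank at least $3$. Let $Z\subseteq A$ be a non-empty finite closed subset. The $S'$-integral points of $\cA\setminus\cZ$ are Zariski dense for some finite $S'\supseteq S$ if and only if $A(K)$ is infinite.
\end{corollary}

\begin{proof}
The condition is clearly necessary. If $A(K)$ is infinite, then $A(K)\otimes\QQ$ is a non-zero vector space over the division algebra $\End_K(A)\otimes\QQ$. So $A(K)$ contains a free group $\Gamma$ of rank $3$. It is Zariski dense and has $\rho=3$, as $A$ is geometrically simple. Since $1/g+2/3<1$, Theorem~\ref{thm:sieve} applies.
\end{proof}

Finally, let $C$ be a smooth projective curve of genus $g\ge3$ with a $K$-rational point, embedded in its Jacobian $J$. Suppose that $J$ is geometrically simple and that $J(K)$ has rank greater than $4g/(g-2)$. For $g\ge11$ this means rank at least $5$. Theorem~\ref{thm:sieve} then applies with $Z=C$. So a positive proportion of the points of $J(K)$ stay off the curve modulo every prime outside a fixed finite set.

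\end{document}
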